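# Recognizing k-map graphs in linear time and map graphs in quartic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A k-map graph is the contact graph of interior-disjoint discs on the sphere, at most k of which meet at any point. We show that k-map graphs can be recognized in linear time for every fixed k. No polynomial algorithm was known for any k ≥ 5, and the best bound for k = 4 was cubic. We also recognize map graphs, where k is unbounded, in O(n⁴) time. The only previous algorithm has an exponent estimated at about 120. Both results follow from a structure theorem: each of these classes has a finite system of local reduction rules, and every large member admits linearly many disjoint reductions.

## 1. Introduction

Map graphs were introduced by Chen, Grigni and Papadimitriou [7]. We use their combinatorial characterization as the definition (see also [1, Property 1]).

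A *k-witness* of a graph G is a planar bipartite graph W whose two sides are V(G), the *nations*, and a set of *points*. Every point has degree at most k, and two nations are adjacent in G exactly when they have a common neighbour in W. A *k-map graph* is a graph that has a k-witness. The *map graphs* are the case k = ∞.

### Previous results

- The 3-map graphs are the planar graphs [7].
- For k = 4, the best algorithm takes O(n³) time. It is due to Brandenburg [6] and builds on the cubic algorithm for hole-free 4-maps [8].
- For every fixed k ≥ 5, polynomial-time recognition was open. Angelini et al. [1] state this problem explicitly.
- For k = ∞, Thorup [17] gave a polynomial algorithm in an extended abstract. Its exponent is estimated at about 120, no complete proof has appeared, and it does not handle finite k (see [1, 8]).
- Linear time was known for inputs of bounded treewidth [1] and for outerplanar witnesses [13].

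### New results

**Theorem A.** For every fixed finite k, k-map graphs can be recognized in linear time.

**Theorem B.** Map graphs can be recognized in O(n⁴) time.

Both are deterministic decision algorithms. Each uses a finite table of rules, which we prove to exist but do not list. We do not construct a witness, and we do not treat hole-free maps.

### Method and credit

Brandenburg [5] recognizes optimal 1-planar graphs, a subclass of the 4-map graphs, by a reduction system. His rules can be checked locally without knowing an embedding, and one of them applies to every member of the class outside an explicit base family. We carry this idea over to all k-map graphs.

General machinery for reduction systems exists for classes of bounded treewidth [2, 4]. Our classes have unbounded treewidth. We therefore prove an irrelevant-vertex theorem in the sense of Robertson and Seymour [15]. This is the main work (Sections 4–6).

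Using irrelevant vertices to obtain linear-size representatives follows Baste, Sau and Thilikos [3]. Our weak edges resemble the crossable edges of [8], and Lemma 6 borrows the thin-triangle idea from hyperbolic geometry.

## 2. Conventions and cited tools

Fix k ∈ {2, 3, …} ∪ {∞}; smaller k are trivial. Constants may depend on k. The k-map graphs are closed under induced subgraphs and disjoint unions.

A point p *contains* its neighbours in W, and N(p) is the set of these nations. Between nations, "adjacent" and "neighbour" refer to G. For P ⊆ V(W), let ∂P be the set of vertices outside P that are joined to P by an edge of W.

To *dissolve* a point p into a nation h ∈ N(p), contract the edge ph and subdivide the resulting nation–nation edges by new points. This preserves planarity and all adjacencies that involve h.

We use the following known results.

**(T1)** [9] Call two graphs with σ numbered terminals equivalent if gluing any third graph along the terminals gives a planar result for both or for neither. For each σ there are finitely many classes, called *planarity types*.

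**(T2)** [11] In any colouring of the pairs i < j from a sufficiently large set of integers, there are six integers on which the colour is constant, or depends injectively on i, on j, or on the pair (i, j).

**(T3)** [16] A planar graph of treewidth w has a grid minor of side Ω(w).

**(T4)** [12] For q ≤ N, an N-vertex planar graph is the union of O(N/q) subgraphs, called regions, with at most q vertices each. Each region has O(√q) vertices that also lie in other regions.

**(T5)** [18, Section 6] Fix a first-order formula and a class of coloured graphs of bounded expansion. After linear-time preprocessing, one can recolour a vertex in constant time. One can also report a satisfying tuple, or that none exists, in constant time.

**(T6)** [10, Theorem 1 and Corollary 2] Let 𝒞 be a first-order transduction of a class of bounded expansion. There are a class 𝒟 of bounded expansion and a first-order interpretation I such that, given G ∈ 𝒞, a coloured graph H ∈ 𝒟 with G = I(H) can be computed in O(n⁴) time.

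## 3. Reduction rules

A *labelled graph* H has a label λ(u) ∈ {0, 1, 2, …} on each vertex u. A *context* is a graph K with vertex subsets M₁, M₂, …, and with M₀ = ∅. The graph H ⊕ K is the disjoint union of H and K, together with all edges from each u ∈ V(H) to M_{λ(u)}.

A *rule* is a pair (H, H′) of labelled graphs such that:

- H′ has fewer vertices than H;
- every label of H′ occurs in H;
- for every context K, the graph H ⊕ K is a k-map graph if and only if H′ ⊕ K is.

We call H *reducible* if there is such a rule.

**Lemma 1.** For every c there is σ with the following property. Let G be a k-map graph with V(G) = L ⊔ R, and suppose the L–R edges form a union of c complete bipartite graphs. Then G has a k-witness W and a set S of at most σ vertices of W such that no component of W − S meets both L and R.

*Proof.* Start with any k-witness W.

*Step 1.* We find a bounded set S such that any two adjacent nations l ∈ L∖S and r ∈ R∖S lie in a common point p(l,r) ∈ S. It suffices to treat one complete bipartite graph.

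Choose its edges l₁r₁, l₂r₂, … greedily. After each choice, put into S all chosen nations and, for all i and j so far, a point q_{ij} containing l_i and r_j. The next edge must have no end in S and no common point in S.

Suppose this continues long enough to apply (T2) to the colouring q_{ij}, i < j. Rename the six indices 1, …, 6. If the colour is constant, then q₁₂ = q₂₃ = q₃₄ contains both r₃ and l₃, contrary to the choice of l₃r₃. In the other cases we get a K₃,₃ minor on l₁, l₂, l₃ and r₄, r₅, r₆, by contracting every q_{ij} into l_i or every q_{ij} into r_j. So the process stops after boundedly many steps.

*Step 2.* Call a point o ∉ S *heavy* if there are three paths of length at most 2 from o to S that are disjoint apart from o. We may take their inner vertices outside S.

Colour the nations outside S at random with colours 1, 2, 3. With probability at least 1/27, the inner vertex of the j-th path of o, if there is one, has colour j for each j. Three such points with the same ordered triple of ends would give a K₃,₃ minor. Hence there are at most 54|S|³ heavy points.

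*Step 3.* Let o ∉ S be a point that is not heavy and contains some l ∈ L∖S and some r ∈ R∖S. Because of the path o, l, p(l,r), it contains at most one nation of S.

Suppose it contains one such nation h. Then any two nations of N(o)∖S have a common point in S. Indeed, if l and l′ did not, then oh and the paths o, l, p(l,r) and o, l′, p(l′,r) would make o heavy. The same holds on the R side. So we may dissolve o into h.

Suppose it contains none. Then, on at least one side, any two nations of N(o) have a common point in S. Otherwise, take pairs l, l′ and r, r′ without one. The three paths

o, l, p(l,r);  o, r, p(l′,r);  o, l′, p(l′,r′)

would make o heavy. So we may delete the edges from o to that side.

These changes leave the points of S untouched and preserve G. Finally, add the heavy points to S. ∎

**Lemma 2.** There is a nondecreasing function g such that every labelled graph with at most c labels and more than g(c) vertices is reducible.

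*Proof.* We may assume the labels lie in {0, …, c}. Take σ from Lemma 1.

A *half* of H is a bipartite graph of nations and points with at most σ numbered terminals, subject to the following conditions.

- Its nations are the vertices of H and some additional terminals, called *guests*.
- Points have degree at most k, and no terminal point contains a guest.
- Nonadjacent vertices of H have no common point.
- Adjacent vertices of H have a common point, unless both are terminals.

The *profile* of a vertex of H consists of its label, its terminal number if it has one, the terminal points that contain it, and the guests with which it has a common point. The *record* of a half consists of:

- its planarity type;
- the kind of each terminal (point, guest, or vertex of H);
- the degrees of the terminal points, if k is finite;
- which pairs of terminal nations have a common point, and which are adjacent in H;
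- the set of profiles that occur.

There are finitely many records.

By Lemma 1, a k-map graph H ⊕ K has a witness that is a half of H glued along S to a remainder. The half consists of S, the components of W − S that meet V(H) with their edges to S, and the edges inside S incident with V(H).

Replace this half by a half of another labelled graph H′ with the same record. The result is planar and respects the degree bound. Pairs inside K and pairs inside H′ are represented correctly, by the definitions of half and record. Each vertex of H′ has common points with the same vertices of K as a vertex of H with the same profile, and these two vertices have the same label. So the result is a k-witness of H′ ⊕ K.

Classify labelled graphs by their set of labels and the set of records of their halves. There are finitely many classes, and members of one class are interchangeable in every context. Choose g(c) at least as large as the order of a smallest member of each class. ∎

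## 4. Extracting one side of an induced cycle

A map graph can have very different witnesses, and a clique that is a point in one need not be a point in another. This section shows that, along a suitable cycle, any witness can be brought into a prescribed form.

Let V(G) = A ⊔ Z ⊔ B, where Z induces a cycle z₁…z_m with m ≥ 4. Indices are taken modulo m. Let K_i be the set of vertices of B adjacent to both z_i and z_{i+1}.

An edge of G[B] is *weak* if both its ends lie in one K_i, and *strong* otherwise. A *class* is a component of the graph on B formed by the strong edges. A class is *short* if its neighbours in Z all lie in one set {z_i, z_{i+1}}, and *long* otherwise.

We call (A, Z, B) a *seam* if there are sets X_i ⊆ A and Y_i ⊆ K_i, for each i both empty or both nonempty, such that the following hold.

- **(S1)** Every vertex of B has at most two neighbours in Z.
- **(S2)** The A–B edges are exactly the pairs in ⋃(X_i × Y_i). Each X_i ∪ Y_i ∪ {z_i, z_{i+1}} is a clique of size at most k.
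- **(S3)** G[B] remains connected when the edges inside each Y_i are deleted.
- **(S4)** Exactly one class, B₀, is long.
- **(S5)** No vertex of ⋃X_i is adjacent to all of N(B) ∩ Z.

In a seam the sets K_i are disjoint, and each short class meets exactly one of them. Let L_i be the union of the short classes that meet K_i. Then

(∗) K_i ⊆ B₀ ∪ L_i, and all neighbours of L_i in B ∪ Z lie in L_i ∪ K_i ∪ {z_i, z_{i+1}}.

If L_i ≠ ∅, then B₀ meets K_i, since G[B] is connected. Hence N(B₀) ∩ Z = N(B) ∩ Z.

**Lemma 3.** Let (A, Z, B) be a seam of a k-map graph G. Then G[B ∪ Z] has a plane k-witness with a facial cycle z₁P₁z₂…z_mP_m such that N(P_i) = Y_i ∪ {z_i, z_{i+1}} for all i.

*Proof.* Let W be a plane k-witness of G. No point contains three vertices of Z. Call x ∈ ⋃X_i *wide* if it has at least three neighbours in Z.

A *shield* of x is a cycle of W whose nations are x and either one vertex of Z or two consecutive vertices of Z. Every point of a shield contains one of these vertices of Z. So no such point contains two of the remaining vertices of Z. The remaining vertices form a path in G, and therefore lie on one side of the shield. We call that open side the *front*, and the other the *back*.

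*Step 1.* Let x ∈ X_i be wide, and write {u,w} = {z_i, z_{i+1}}. We claim:

1. Every point that contains x, u and w contains all of Y_i.
2. If there is no such point, then Y_i lies in the back of every shield with nations x, u, w. Such a shield exists and has no chord.

Let y ∈ Y_i. Let Z* consist of Z∖{u,w} and all points containing one of these nations. Let y* consist of y and all points containing y. Both sets are connected in W and joined to each of x, u, w. They are disjoint by (S1).

A point containing x, u and w is not in Z*. If it were not in y* either, we would have a K₃,₃ minor. This proves (1).

In (2), any three points for the pairs xu, uw, wx are distinct and give a chordless shield. If y were in the front, then Z*, y* and their edges to x, u, w would avoid the back. Replacing the contents of the back by one vertex joined to x, u, w would give a plane graph with a K₃,₃ minor. This proves (2).

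*Step 2. If x is wide, no vertex of B₀ lies in the back of a shield of x.*

Let Σ be the set of vertices of B₀ that do. Let y ∈ Σ lie in the back of the shield Γ.

Every neighbour z ∈ Z of y is adjacent to x. This is clear if z is on Γ. Otherwise a common point of y and z lies on Γ. It is not a point between two vertices of Z on Γ, since it would then contain three. So it contains x. By (S5), it follows that Σ ≠ B₀.

It remains to show that every strong neighbour y′ of y lies in Σ, since this forces Σ = ∅. Suppose y′ is in the front of Γ. A common point o of y and y′ lies on Γ. As yy′ is strong, o contains exactly one vertex u of Z, and hence contains x. So x ∈ X_j and y′ ∈ Y_j for some j, where {z_j, z_{j+1}} = {u,w}.

If no point contains x, u and w, then y′ ∈ Σ by (2). Otherwise let p be such a point. Then p ≠ o, and p contains y′ by (1). Consider the shield x, p, u, o. The set Z* from Step 1 avoids this shield and connects u to x through its front. The path p, y′, o is disjoint from Z*, so it runs through the back. Again y′ ∈ Σ.

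*Step 3: four types of index.* Write u = z_i and w = z_{i+1}.

- **Type 1:** X_i contains a vertex that is not wide. Choose one and call it a *marker*. Its neighbourhood in B ∪ Z is exactly Y_i ∪ {u,w}.
- **Type 2:** i is not of type 1, and some point contains u, w and a vertex of X_i. By (1) and (S2), its nations in B ∪ Z are exactly Y_i ∪ {u,w}. This point will be P_i.
- **Type 3:** X_i ≠ ∅ and neither case above holds. Choose x ∈ X_i and a shield Γ_i with nations x, u, w. Let T_i be its back.
- **Type 4:** X_i = ∅. Let Γ_i be a cycle of W whose nations are z₁, …, z_m. No point of Γ_i contains both ends of a strong edge, so B₀ lies on one side. Let T_i be the other open side.

For types 3 and 4, let p_i be the point between u and w on Γ_i, and put D_i = L_i ∩ T_i. In both types Γ_i is chordless and T_i avoids B₀. In type 3, we have Y_i ⊆ D_i by (2) and (∗).

We claim that p_i is the only point that can contain both a vertex of D_i and a vertex y ∈ B∖D_i. By (∗), such a y lies in L_i ∪ K_i and outside T_i. So the common point lies on Γ_i.

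In type 4, every other point of Γ_i contains a vertex of Z∖{u,w}, which has no neighbour in D_i. In type 3, the other points contain x. Then y would be adjacent to x, so y ∈ Y_i ⊆ D_i, a contradiction. This proves the claim.

*Step 4: surgery.* For each i of type 3 or 4, form a *patch*. It consists of Γ_i, the set D_i, the points containing a nation of D_i, and the edges from these points to D_i and to Γ_i. The patch is drawn in the closed disc T_i ∪ Γ_i.

Delete from W all the sets D_i, and all vertices of A except the markers of type 1. Apart from u and w, the nations still contained in p_i lie in K_i∖D_i, which avoids T_i. So the path u, p_i, w is now part of a face boundary.

Glue a copy of the patch into that face along this path. Use the nations D_i themselves, and fresh copies of all other vertices off the path. The paths for different i are edge-disjoint, so all patches can be inserted at once. By the claim and (∗), the new plane graph represents exactly G[B ∪ Z] on the nations B ∪ Z.

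In type 3, the copy of x has neighbourhood Y_i ∪ {u,w}. Call it a marker too. In type 4, the inner vertices of the copied path Γ_i − p_i have degree two. Replace them by a single point P_i with N(P_i) = {u,w}.

A point containing two markers contains no vertex of B and at most one vertex of Z. Dissolve it into that vertex, or delete it if there is none. Now different markers have disjoint sets of points. Contract each marker together with its points into a single point P_i. Then N(P_i) = Y_i ∪ {u,w}, and by (S2) we have a k-witness of G[B ∪ Z].

By (S3), all of B lies on one side of the cycle z₁P₁…z_mP_m. Delete the points off this cycle that contain no vertex of B. The other side is then a face. ∎

## 5. Finding a convex cycle

Let W be a connected witness drawn in the plane, and let Ω be a closed disc bounded by a cycle ∂Ω of W.

Form W⁺ by adding a new point in each face of W and joining it to every corner of that face at a nation. Then W⁺ is a plane bipartite multigraph whose faces all have length 4. Let d denote distance in W⁺. Two vertices on a common face of W are at distance at most 4.

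Let f be a nondecreasing integer function. Call Ω *f-sparse* if every set P of vertices of W strictly inside Ω contains at most f(|∂P|) nations. Put

r = 2f(7) + 32,  D = 2f(40r) + 28r.

**Lemma 4.** Let b be a nation in Ω, and let 1 ≤ j < d(b, ∂Ω) − 4. Then W has a cycle enclosing b whose vertices all have distance between j and j+4 from b.

*Proof.* Let J be the subgraph of W induced by the vertices at these distances. Let U be the union of the vertices of W at distance less than j from b and their incident open edges and faces. Then U is open, contains b, misses ∂Ω, and has its frontier in J. So b lies in a bounded face of J, and some cycle of J encloses it. ∎

Let H be a subgraph of W⁺. A cycle Γ of H is *convex in H* if the following hold in H.

- **(C1)** A point of Γ contains no nations of Γ except its two neighbours on Γ. Any two nations of Γ with a common point are consecutive on Γ.
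- **(C2)** No point outside Γ contains two nations of Γ.
- **(C3)** If two nations of Γ each have a common point with the same nation outside Γ, then they are consecutive on Γ.

Fix a nation b and a threshold s ≥ 1. Call a nation *admissible* if its distance from b is at least s. Among the cycles of H that enclose b and have only admissible nations, take a shortest one. Among the shortest, take one whose disc is inclusion-maximal. We call this cycle *optimal for (H, b, s)*. Every nation outside it is admissible. Write d_Γ for distance along Γ.

**Lemma 5.** Let Γ be optimal for (H, b, s).

(i) A walk in H between v, v′ ∈ Γ whose nations are all admissible has length at least d_Γ(v,v′).

(ii) A path in H with distinct ends v, v′ ∈ Γ that otherwise runs outside Γ has length greater than d_Γ(v,v′).

(iii) Γ is convex in H.

*Proof.* Let π be a path with admissible nations that meets Γ only in its ends. Together with one of the two arcs of Γ, it forms a cycle enclosing b. So π is at least as long as the other arc. If π runs outside Γ, the new cycle has a larger disc, so the inequality is strict. This gives (ii). Cutting a walk at its visits to Γ gives (i).

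Property (C1) follows from (i), and (C2) follows from (ii). For (C3), suppose that z and z′ are nonconsecutive and that z, q, y, q′, z′ is a walk with y outside Γ. By (C1), q ≠ q′. The walk then contains a path as in (ii), so d_Γ(z,z′) < 4, a contradiction. ∎

A cycle that is convex in H need not be convex in W⁺, because it may press against the boundary of H. The next lemma removes this difficulty.

**Lemma 6.** Suppose Ω is f-sparse and contains a nation a₀ with d(a₀, ∂Ω) ≥ D. Then there are a nation b and a cycle Γ inside Ω such that:

- Γ is convex in W⁺ and encloses b;
- every nation of Γ has distance at least r from b;
- d(Γ, ∂Ω) ≥ r.

*Proof.* For a nation a, let J(a) be the subgraph of W⁺ induced by the ball of radius 7r around a. Let H(a) consist of J(a) and everything in its bounded faces. Choose a so that H := H(a) is inclusion-minimal subject to H(a) ⊆ H(a₀).

Every vertex of H has distance at least D − 7r from ∂Ω. Also, d_H(a,x) ≤ 14r for every nation x of H. Otherwise J(x), and hence H(x), would lie in a bounded face of J(a), contrary to minimality.

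*Step 1: a short cycle suffices.* Suppose some cycle in H of length at most 40r encloses a nation b, and all its nations have distance at least r from b. Let H′ be the part of W⁺ strictly inside Ω, and let Γ be optimal for (H′, b, r).

Then Γ has length at most 40r, so it encloses at most f(40r) nations. Hence all of Γ lies within distance 2f(40r) + 20r of b, and d(Γ, ∂Ω) ≥ r. Convexity in H′ now implies convexity in W⁺, and we are done.

*Step 2: an optimal cycle around a.* Let Γ be optimal for (H, a, r). It exists by Lemma 4. Let y be a nation of Γ that maximizes h = d_H(a,y).

If h ≤ 7r − 2, everything within distance 2 of the nations of Γ lies in J(a). Then Γ is convex in W⁺, and we take b = a. If Γ has length at most 24r, Step 1 applies. Since h and r are even, we may assume that 7r ≤ h ≤ 14r and that Γ is longer than 24r.

Number the vertices of Γ consecutively as γ(t), with γ(0) = y. Let Δ ⊆ H be the part of W⁺ in the closed disc of Γ, and let δ be distance in Δ. Every nation within δ-distance 6r of y is admissible. So Lemma 5(i) gives

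δ(y,v) ≥ min{d_Γ(y,v), 6r} for all v ∈ Γ.  (†)

*Step 3: a nation b with δ(y,b) = 2r and δ(b,Γ) ≥ r.* Consider the edges of Δ between δ-distance 2r and δ-distance 2r+1 from y. Every face boundary contains an even number of them. By (†), Γ contains exactly two. These two are therefore linked by a sequence of such edges in which consecutive edges share an inner face.

This gives nations b₀ = γ(−2r), b₁, …, b_e = γ(2r) with δ(y,b_i) = 2r and δ(b_i,b_{i+1}) ≤ 2.

Suppose each b_i is at δ-distance less than r from some γ(t_i). By (†) we may take r < |t_i| < 3r, with t₀ < 0 < t_e. At a change of sign we obtain a walk of length at most 2r between two vertices that are more than 2r apart on Γ. This walk stays within δ-distance 3r of y, contradicting Lemma 5(i). So some b_i is the required nation b.

*Step 4: a short cycle around b.* Let π₊ and π₋ be shortest paths in H from a to γ(6r) and to γ(−6r). They have length at most h. By Lemma 5(ii) they lie in Δ.

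Let v be a vertex of π₊, and put j = δ(y,v). Then d_H(a,v) ≥ h − j, so the part of π₊ after v has length at most j. By (†), 6r ≤ 2j. The same holds for π₋. Thus both paths stay at δ-distance at least 3r from y.

Let ω be the union of π₊, π₋ and the arc γ(−6r), …, γ(6r). It has at most 2h + 12r ≤ 40r edges. All its vertices have δ-distance at least r from b. Since δ(b,Γ) ≥ r, the same holds for d.

The nation b lies in a bounded face of ω. Otherwise a curve from b that avoids ω would reach Γ off the chosen arc. A shortest path in Δ from y to b avoids π₊ ∪ π₋. Together they would join y to the other arc of Γ, inside the disc and avoiding π₊ ∪ π₋. This is impossible, because π₊ ∪ π₋ connects γ(−6r) to γ(6r).

So a cycle of ω encloses b, and Step 1 applies. ∎

## 6. An irrelevant vertex

**Proposition 7.** Let W be a connected plane k-witness of G. Let Ω be an f-sparse disc containing a nation at distance at least D from ∂Ω. Suppose that no point o in Ω has N(o) ⊆ N(p) for another point p.

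Then some nation b in Ω has the following property. Let G* be any graph that contains G as an induced subgraph, such that no nation in Ω has a neighbour outside G. Then G* is a k-map graph if and only if G* − b is.

*Proof.* Take b and Γ from Lemma 6, and let Δ be the closed disc of Γ. Let C be optimal for (W ∩ Δ, b, r−6). It exists by Lemma 4. Write C = z₁p₁…z_mp_m and Z = {z₁, …, z_m}.

Let 𝔅 be the component of W − C that contains ∂Ω. Let B be its set of nations, and put A = V(G)∖(B ∪ Z). If N(p_i) meets both A and B, put X_i = N(p_i) ∩ A and Y_i = N(p_i) ∩ B. Otherwise put X_i = Y_i = ∅.

Then (S2) holds, and b ∈ A∖⋃X_i. We check the other seam conditions.

*Eight disjoint paths.* By Lemma 4, W has a cycle C′ enclosing b at distances between r−16 and r−12 from b. It lies inside C. Counting along a shortest path from b, it encloses at least (r−16)/2 = f(7) + 8 nations.

If at most seven vertices met all C′–∂Ω paths in W, the vertices they cut off from ∂Ω would violate sparsity. By Menger's theorem, there are eight disjoint C′–∂Ω paths in the annulus between these two cycles. Each path meets C and Γ, so each of C and Γ has at least four nations.

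*Z is induced, and (S1) holds.* By convexity of Γ, a point outside Δ contains at most one nation in Δ, and every edge of W between vertices in Δ lies in Δ. Hence (C1) and (C2) for C hold in all of W. In particular, Z induces a cycle. By (C3) for C, every vertex of B in Δ has at most two neighbours in Z.

Now let y be a nation outside Δ. By (C3) for Γ, it has common points with at most two nations of Γ. If y lies in no point of Γ, these are its only possible neighbours in Δ. If y lies in a point p of Γ, then the two nations are those next to p, and y lies in no other point of Γ. In that case all its neighbours strictly inside Γ are reached through p. So the neighbours of y in Δ number at most two or form a clique. Either way, at most two lie in Z.

*(S5).* Let v₁, …, v₈ be the last vertices on C of the eight paths. Each is a nation in N(B) ∩ Z, or a point whose two neighbours on C are in N(B) ∩ Z.

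Suppose x ∈ ⋃X_i is adjacent to all of N(B) ∩ Z. Then W has a walk of length at most 3 from x to each v_t. These walks stay within distance 1 of C, and hence in the open annulus. The eight paths are cyclically ordered in the annulus. Reaching the one opposite x takes at least four steps, a contradiction.

*(S3).* We prove more: G[B] stays connected when the edges inside each N(p_i) are deleted.

Suppose y, y′ ∈ B ∩ N(p_i) lie in a point o of 𝔅. This point is in Ω, so it contains some y″ ∉ N(p_i). By (S1), y″ ∉ Z, so y″ ∈ B. Also by (S1), neither y nor y′ lies in any other p_j. So the edges yy″ and y″y′ survive the deletion. As 𝔅 is connected, the claim follows.

*(S4).* We first show: if K_i ⊄ N(p_i), then at most one long class meets K_i.

Write u = z_i and w = z_{i+1}. For y ∈ K_i∖N(p_i), choose a path u, q, y, q′, w, called the *ear* of y. Its points lie outside C by (S1), and they are distinct by (C2). Let T_y be the open region outside C bounded by the ear and the path u, p_i, w. It contains B ∩ N(p_i).

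A long class F with y ∉ F avoids T_y. Indeed, any vertex of F contained in q or q′ is joined to y by a weak edge, so it lies in K_i. So does any vertex of F contained in p_i. Hence no strong edge of F passes through the boundary of T_y, and F lies on one side of it. Moreover, F has a neighbour in Z∖{u,w}, and no point on this boundary contains such a vertex. So F lies outside T_y. In particular, F avoids N(p_i).

Suppose distinct long classes F and F′ contain vertices v, v′ ∈ K_i. Choose y ∈ K_i∖N(p_i), say with y ∉ F. Applying the previous paragraph to y, then to v, then to v′, we find that v, v′ ∉ N(p_i), that v′ ∉ T_v, and that v ∉ T_{v′}.

Since v′ ∉ T_v, the ear of v′ avoids T_v. Hence T_v ⊆ T_{v′}. The nation v is in the closure of T_v but not on the ear of v′, so v ∈ T_{v′}. This contradiction proves the statement.

Now *link* two classes at i if they are joined by an edge that lies inside K_i but not inside N(p_i). By the proof of (S3), the links connect all classes. A short class has links at only one index.

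If there were two long classes, a closest pair would be connected by links at a single index i. Both would meet K_i, and K_i ⊄ N(p_i), which we have excluded. If there were no long class, then N(B) ∩ Z would lie in one set {z_i, z_{i+1}}. The eight distinct vertices v_t exclude this. So (S4) holds.

*Passing to G\*.* We may assume G* is connected. The part of W not strictly inside Ω is connected, and its nations have no neighbours in Z. So these nations lie in one class.

Add V(G*)∖V(G) to B. The new vertices only enlarge that class, and they have no neighbours in A ∪ Z. Thus we have a seam of G*. Since b ∈ A∖⋃X_i, we also have a seam of G* − b.

Suppose G* − b is a k-map graph. Lemma 3 gives a witness W_B of G*[B ∪ Z] with a facial cycle z₁P₁…z_mP_m. We insert it into W in place of 𝔅, after two adjustments.

First, if N(p_i) meets B but not A, then no edge at p_i enters the inside of C. Draw a new point containing only z_i and z_{i+1} just inside C, and reroute C through it. The old point joins 𝔅. Now N(p_i) ∩ B = Y_i for every i.

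Second, call a vertex of C an *attachment* if it has an edge to 𝔅. If z_i is not an attachment, all its neighbours in B lie in Y_{i−1} ∪ Y_i. We may then delete from W_B the edges from z_i to points off the facial cycle.

Identify P_i with p_i. The part of W_B off its facial cycle is now drawn in a disc and joined only to attachments, in the cyclic order of C. Contract 𝔅 to one vertex in W and remove parallel edges. The edges of this vertex reach the attachments in the same cyclic order, up to reflection. So we can replace the vertex by that drawing.

The result is planar and all its points have degree at most k. It represents G*[A ∪ Z] as W does, G*[B ∪ Z] as W_B does, and the A–B edges at the points p_i. So G* is a k-map graph. The converse holds because the class is hereditary. ∎

## 7. Reductions are unavoidable

Call a witness *reduced* if every point has degree at least 2, and N(o) ⊄ N(p) for all distinct points o and p. Every k-map graph has a reduced k-witness.

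By Euler's formula, a reduced witness with n nations has at most 3n points of degree 2 and at most 2n points of larger degree. So it has at most 6n vertices.

Let W be a reduced k-witness of G, and let P ⊆ V(W). Let G_P be the subgraph of G induced by the nations of P. Label each such nation u by the following subset of ∂P: the points that contain u, and the nations that have a common point with u inside P. The empty set plays the role of label 0.

The label of u determines its neighbours outside G_P. So G = G_P ⊕ K for some context K.

Call P *lean* if G_{P′} is not reducible for any P′ ⊆ P. Put f(t) = g(2^t). By Lemma 2, a lean set P has at most f(|∂P|) nations. We now improve this bound to a linear one. Let D be the constant of Section 5 for this f.

**Lemma 8.** There is a constant β such that every lean set P has at most β(|∂P| + 1) nations.

*Proof.* Let |∂P| ≤ t, where t ≥ 1.

*The graph W[P ∪ ∂P] has treewidth O(√t).* Suppose the treewidth exceeds a sufficiently large multiple of D√t. Embed W in the sphere. By (T3), this subgraph contains more than t families of D+4 disjoint nested cycles, whose outermost cycles bound disjoint closed discs. One of these discs avoids ∂P. Let C₁, C₂, … be its cycles, from the outside in, and let Ω be the disc of C₃.

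Delete from W the nations outside P, and let W₀ be the component that contains C₁. It is a connected witness of a component of G_P.

Every vertex of W₀ in the disc of C₁ lies in P, because it is connected to C₁ within a disc that avoids ∂P. Those strictly inside C₁ have the same neighbours in W₀ as in W. Consequently:

- every nation of W₀ in Ω has label 0;
- Ω is f-sparse in W₀, because subsets of P are lean;
- no point of W₀ in Ω has its set of nations contained in that of another point.

A nation on the innermost cycle has distance at least D from ∂Ω in W₀⁺. So Proposition 7 applies to W₀, with G* = G_P ⊕ K for an arbitrary context K. It shows that (G_P, G_P − b) is a rule. This contradicts leanness.

*The recurrence.* Let s(t) be the maximum number of nations in a lean set P with |∂P| ≤ t, over all reduced k-witnesses. This number is finite.

By the treewidth bound, there is a constant c with the following property. Deleting at most c√t vertices splits W[P ∪ ∂P] into two parts with no edges between them, each containing at most 2t/3 vertices of ∂P. The intersections of these parts with P are lean. Therefore

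s(t) ≤ c√t + s(t₁ + c√t) + s(t₂ + c√t)

for some t₁, t₂ ∈ [t/3, 2t/3] with t₁ + t₂ = t.

Choose t₀ so large that t − 8c√t ≥ 1 for all t ≥ t₀/3. Put α = max{1, s(t₀)}. We claim that s(t) ≤ α(t − 8c√t) for all t ≥ t₀/3.

This is clear for t ≤ t₀. For larger t, both arguments in the recurrence lie in [t₀/3, 0.8t]. Also √t₁ + √t₂ ≥ 1.39√t. By induction,

s(t) ≤ αt + αc√t·(3 − 8·1.39) ≤ α(t − 8c√t).

The lemma follows. ∎

A *match* of a rule (H, H′) in G is an identification of H with an induced subgraph of G such that G = H ⊕ K for some context K. Equivalently, vertices with equal labels have the same neighbours outside the subgraph, and vertices with label 0 have none.

**Theorem 9.** There are a constant q and a finite set ℛ of rules, each with a left side of at most q vertices, such that every k-map graph with n ≥ q vertices has at least n/(2q) vertex-disjoint matches of rules in ℛ. If k is finite, the matched vertices can be taken to have degree at most kq.

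*Proof.* Apply (T4) to a reduced witness. Let P_j be the set of vertices that lie only in region j. Then |∂P_j| = O(√q).

By Lemma 8, the number of nations that lie in several regions or in a lean P_j is O((β+1)n/√q). Choose q so that this is at most n/2.

Then at least n/(2q) of the sets P_j are not lean. Each of them contains a set P′ such that G_{P′} is reducible. A nation of P′ lies in at most q points, so its degree in G is at most kq.

Let ℛ contain one rule for each reducible labelled graph with at most q vertices, up to isomorphism and renaming of the nonzero labels. ∎

## 8. The algorithms

For finite k, we consider only matches whose vertices have degree at most kq. The algorithm works in rounds. If the current graph has fewer than q vertices, we answer from a finite table. Otherwise we do the following.

1. Compute a maximal family of vertex-disjoint matches of rules in ℛ.
2. If the family has fewer than n/(2q²) members, reject.
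3. Apply all the rules in the family, and start the next round.

**Correctness.** Applying a rule preserves the answer for every graph.

Applying one rule also preserves all matches disjoint from it. Indeed, each new vertex has the same neighbours outside the replaced part as an old vertex with the same label. So step 3 is valid.

In a k-map graph, a maximal family must meet each of the n/(2q) disjoint matches of Theorem 9. Each member of the family meets at most q of them. So step 2 never rejects a k-map graph.

**Finding matches.** Give all vertices the colour "unused". Being a match on unused vertices is expressed by a fixed first-order formula for each rule. We repeatedly ask for such a match and recolour its vertices.

The subroutines below have guaranteed behaviour only on k-map graphs. We therefore run them with a time limit, and reject if they exceed it or fail. We check every reported match directly, including disjointness, and reject if a check fails. Only valid rules are ever applied, so the algorithm is correct on all inputs.

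*Proof of Theorem A.* Draw each edge uv of a k-map graph along a path u, p, v of a witness. Crossings occur only near points, and each edge has at most k² of them. Graphs with boundedly many crossings per edge form a class of bounded expansion [14]. In particular they have O(n) edges, and we reject denser graphs at the start of each round.

By (T5), step 1 takes O(n) time. The matched vertices have bounded degree, so checking and applying the rules also takes O(n) time. Each round removes at least a 1/(2q²) fraction of the vertices. The total time is therefore linear. ∎

*Proof of Theorem B.* Map graphs are first-order interpretable in 2-coloured planar graphs, namely their witnesses. So (T6) applies.

In each round, compute in O(n⁴) time a coloured graph H, from a fixed class of bounded expansion, with G = I(H). Translate the match formulas through I and apply (T5) to H. This performs step 1 in O(n⁴) time. Checking and applying the rules takes O(n²) time. The number of vertices decreases geometrically, so the total time is O(n⁴). ∎
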